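\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathbf G}
\newcommand{\p}{\mathfrak p}
\newcommand{\Af}{\mathbb A_f}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}

\title[Subvarieties of small degree]{Subvarieties of small degree on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G35; Secondary 11F70, 14C17, 22E40}
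\keywords{Unitary Shimura varieties, special cycles, Heegner divisors, Arthur parameters, monodromy}

\begin{document}
\begin{abstract}
We prove that a subvariety of dimension greater than $n/2$ in a unitary Shimura variety of signature $(n,1)$ either lies in a special divisor or has degree at least a constant multiple of the degree of the ambient variety.
The constant depends only on $n$ and on the norm of one split prime at which the level is maximal.
The main step bounds the local mass of an effective cycle in terms of its cohomology class.
We deduce that the index of the adelic monodromy group of a subvariety of this dimension lying in no special divisor is at most almost linear in its degree.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The special cycles on a unitary Shimura variety are cut out by rational vectors of the underlying Hermitian space.
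Their cohomology classes are the Fourier coefficients of modular forms \cite{KM}.
On compact ball quotients, they generate the Hodge classes of low codimension together with the rational $(1,1)$-classes \cite{BMM}.
In codimension one, Yao \cite{Yao} recently proved, under hypotheses on the lattice and the field, that a modular form whose divisor is a combination of Heegner divisors is a Borcherds product.
These results describe special cycles and the relations among them, but they do not tell us how to recognize a special cycle among all subvarieties.
We show that, above the middle dimension, small degree forces a subvariety to lie in a special divisor.

Lower bounds for degrees of subvarieties of ball quotients are usually derived from the volume estimate of Hwang and To \cite{HT}.
Brunebarbe \cite{Bru} proved that the minimal volume of a subvariety tends to infinity with the level, and Memariansorkhabi \cite{Mem} bounded it in terms of the systole.
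Such bounds also apply to special cycles, and they are small powers of the volume.
At principal level $M$ over an imaginary quadratic field, the injectivity radius gives about $M^{2d}$ in dimension $d$, whereas the ambient variety has degree about $M^{n^2+2n}$.
Fr\k{a}czyk and Lowe \cite{FL} obtained a bound linear in the volume for minimal submanifolds of codimension at most two in octonionic hyperbolic manifolds.
Their proof uses the large spectral gap of these spaces.
On the ball quotients considered here, the special cycles rule out both such a gap and such a bound.
We prove that, for subvarieties of more than half the dimension, special divisors account for every exception.

\subsection{Main results}
Let $E$ be a CM field with maximal totally real subfield $F$.
Let $V$ be a Hermitian space over $E$ of signature $(n,1)$ at one real place and positive definite at the others, with $n\geq3$.
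Put $\GG=\mathrm{SU}(V)$, and let $\Af$ denote the finite adeles of $F$.
For a neat compact open subgroup $K\subset\GG(\Af)$, put $\Gamma=\GG(F)\cap K$ and $X_K=\Gamma\backslash\D$, where $\D$ is the complex $n$-ball.
This quotient is noncompact exactly when $F=\mathbb Q$, and we allow both cases.

Let $\Omega$ be the Chern form of the tautological line bundle $\LL$.
For a cycle $Z$ of pure dimension $d$ on $X_K$, define its degree and its density by
\[
\deg Z=\int_Z\Omega^d,\qquad \delta(Z)=\frac{\deg Z}{\deg X_K}.
\]
A \emph{special divisor} is the image of $\D\cap\mathbb P(x^\perp)$ for a vector $x\in V$ of totally positive norm.
These are the irreducible components of Heegner divisors.
Subvarieties are closed, algebraic and irreducible, and we call one \emph{generic} if it lies in no special divisor.

A finite place $\p$ of $F$ is \emph{good} for $K$ if it splits in $E$ and $K=K_\p K^\p$, where $K_\p$ is a maximal compact subgroup of $\GG(F_\p)\simeq\mathrm{SL}_{n+1}(F_\p)$.
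All but finitely many split places are good.

\begin{theorem}\label{thm:main}
For every $n\geq3$ and every prime power $q$, there is a constant $c(n,q)>0$ with the following property.
If $K$ has a good place of norm $q$, then every generic subvariety $Z\subset X_K$ of dimension greater than $n/2$ satisfies
\[
\deg Z\geq c(n,q)\deg X_K.
\]
\end{theorem}

The constant is independent of $E$, of $V$, and of the level away from one place.
There is no hypothesis on the singularities or the normal bundle of $Z$.
Complete intersections show that the order of magnitude is optimal; see Subsection \ref{subsec:limits}.
For unrestricted levels we lose an arbitrarily small power.

\begin{theorem}\label{thm:all}
Fix $V$, a neat level $K_0$, and $\varepsilon>0$.
There is $c>0$ such that, for every open subgroup $K\subset K_0$, every generic subvariety $Z\subset X_K$ of dimension greater than $n/2$ satisfies $\deg Z\geq c\,(\deg X_K)^{1-\varepsilon}$.
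\end{theorem}

Both statements rest on an inequality valid for all effective cycles.
Fix a smooth invariant kernel $\kappa(x,y)\geq0$ on $\D$, with $\kappa\geq1$ when $\dist(x,y)\leq1$ and $\kappa=0$ when $\dist(x,y)\geq2$.
For an effective cycle $T$ of pure dimension $d>n/2$, with real coefficients and preimage $\widetilde T$ in $\D$, define the \emph{local mass}
\[
f_T(x)=\int_{\widetilde T}\kappa(x,\cdot)\,\Omega^d.
\]
Let $\eta_T$ be the square integrable harmonic form representing the class of $T$.
Throughout, $\|\cdot\|$ is the $L^2$-norm for the invariant probability measure.

\begin{theorem}\label{thm:mass}
If $K$ has a good place of norm $q$, then every effective cycle $T$ on $X_K$ of pure dimension greater than $n/2$ satisfies
$\|f_T\|\leq C(n,q)\,\|\eta_T\|$.
\end{theorem}

In particular, an effective cycle of codimension $r<n/2$ in the class of $\Omega^r$ cannot concentrate near a set of small volume.

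\subsection{Methods of proof}
The local mass of a subvariety of dimension greater than $n/2$ grows too quickly to be tempered.
This comparison of a monotonicity formula with the decay of spherical functions is the one used in \cite{FL}.
By the endoscopic classification, the resulting exceptional eigenvalues belong to a fixed finite set, as shown by Bergeron and Clozel \cite{BC}.

If Theorem \ref{thm:mass} failed, a sequence of counterexamples would therefore have a limit containing a positive eigenfunction of lowest eigenvalue.
We study it through its local shapes, in the spirit of \cite{Sul} and \cite{ABB}.
A Perron--Frobenius argument shows that Hecke translation does not change the local shape.
Hence every homogeneous function of the eigenfunction and its real translates satisfies the same Hecke relation as the eigenfunction itself.
Arthur parameters turn this relation into a differential equation, in analogy with Howe's principle that a singular automorphic form is singular at every place \cite{How}.
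The symbol of that equation forces the shape to be that of a sub-ball.
Near a sub-ball there is a closed, strictly positive, square integrable form of degree $2d$, and this form detects the cohomology class of the cycle.

We then argue by induction on the codimension.
A gap argument for multiplicities, of the type used in \cite{Fal} and \cite{EKL}, places any union of generic subvarieties of small total density inside an effective cycle of bounded class.
Theorem \ref{thm:mass} bounds the local mass of that union.
On the other hand, the Hecke translates of a generic subvariety of very small density are distinct and accumulate near one another.
The use of Hecke translates and monodromy to detect special subvarieties goes back to the work of Edixhoven and Yafaev \cite{EY}.

\subsection{Applications to monodromy and to zero loci}
For a subvariety $Z\subset X_K$, let $\Gamma_Z\subset\Gamma$ be the image of the fundamental group of its smooth locus, and let $\overline\Gamma_Z$ be its closure in $K$.
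Nori's weak Lefschetz theorem \cite{Nor} bounds the index of such an image when the normal bundle is positive.
The following bound requires no positivity.

\begin{corollary}\label{cor:monodromy}
Let $Z\subset X_K$ be generic of dimension greater than $n/2$.
If $\p$ is a good place of norm $q$, then
\[
[K:\overline\Gamma_ZK_\p]\leq c(n,q)^{-1}\delta(Z).
\]
Moreover, $[K:\overline\Gamma_Z]\leq C(V,K,\varepsilon)(\deg Z)^{1+\varepsilon}$ for every $\varepsilon>0$.
\end{corollary}

The divisor of a Borcherds product splits into arbitrarily many components in the congruence tower.
The next statement shows that, for levels prime to $\p$, unbounded splitting in codimension below $n/2$ takes place only inside special divisors.

\begin{corollary}\label{cor:components}
Suppose that $K$ has a good place of norm $q$, and let $r<n/2$.
The common zero locus of any set of modular forms of weight $k$ on $X_K$ has at most $k^r/c(n,q)$ generic components of codimension $r$.
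\end{corollary}

\noindent\textbf{Outline.}
Sections \ref{sec:balls} and \ref{sec:spectrum} contain the geometric and automorphic preliminaries.
Section \ref{sec:limit} determines the limits of localized eigenfunctions, and Section \ref{sec:mass} proves Theorem \ref{thm:mass}.
Section \ref{sec:interpolation} gives the interpolation argument.
The remaining results are proved in Section \ref{sec:degree}.

\section{Ball quotients and their subvarieties}\label{sec:balls}

Put $N=n+1$ and $G=\mathrm{SU}(n,1)$.
Unless stated otherwise, implied constants depend only on $n$.

\subsection{The ball and its sub-balls}
We identify $\D$ with the unit ball in $\mathbb C^n$, with origin $o$, stabilizer $K_\infty$, and holomorphic sectional curvature $-4$.
With $dd^c=(i/2\pi)\partial\overline\partial$, one has $\Omega=-dd^c\log(1-|z|^2)$.
Let $\Delta\geq0$ be the Laplacian and put
\[
\lambda(b)=4b(n-b).
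\]
This function decreases on $[n/2,n]$.
For $\xi\in\partial\D$, the function $p_\xi(z)=(1-|z|^2)/|1-\langle z,\xi\rangle|^2$ satisfies $\Delta p_\xi^b=\lambda(b)p_\xi^b$.
For $n/2<b<n$, the spherical function of eigenvalue $\lambda(b)$ is comparable to $e^{-2(n-b)t}$ at large distance $t$, and the Green kernel of $\Delta-\lambda(b)$ is comparable to $e^{-2bt}$.

For $0<m<n$, write $z=(z',z'')\in\mathbb C^m\times\mathbb C^{n-m}$.
Let $Y_m=\{z''=0\}$, let $H_m\subset G$ be its stabilizer, and put $t=\dist(z,Y_m)$.
The function
\[
u_m(z)=(\cosh t)^{-2m}=\left(\frac{1-|z|^2}{1-|z'|^2}\right)^m
\]
is the average of $p_\xi^m$ over $\partial Y_m$, so $\Delta u_m=\lambda(m)u_m$.
The subset $\{t\leq R\}$ of $H_m\backslash G$ is compact, and its measure is comparable to $e^{2nR}$ for large $R$.
Hence
\begin{equation}\label{eq:L2}
e^{-2bt}\in L^2(H_m\backslash G)\qquad\text{for }b>n/2.
\end{equation}

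Write $X=X_K$, and let $X^*$ be its Baily--Borel compactification, which adds finitely many points.
The bundle $\LL$ extends to an ample bundle on $X^*$, and sections of its powers extend as well.
The degree of a subvariety is the $\LL$-degree of its closure \cite{Mum}.
By strong approximation, $X_K=\GG(F)\backslash(\D\times\GG(\Af))/K$.
We regard functions at all levels as elements of
\[
\HH_V=L^2\bigl(\GG(F)\backslash(G\times\GG(\Af))\bigr).
\]
The density and the local mass of a cycle are unchanged by pullback to a finite cover.

\subsection{Generic subvarieties}
Let $\widetilde Z\subset\D$ be an irreducible component of the preimage of a subvariety $Z$.
For a suitable base point, $\Gamma_Z$ is its stabilizer in $\Gamma$.

\begin{lemma}\label{lem:stabilizer}
Let $Z\neq X$ be generic of dimension greater than $n/2$.
Then $\Gamma_Z$ has finite index in the stabilizer $\Lambda$ of $\widetilde Z$ in $\GG(F)$.
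In particular, $\Lambda$ is relatively compact in $\GG(\Af)$.
\end{lemma}

\begin{proof}
Suppose that $Z$ lies in a proper Shimura subvariety.
This is a finite volume quotient of a sub-ball $\D\cap\mathbb P(U)$, where $U\subset V\otimes_E\mathbb C$ has dimension greater than $N/2$.
The stabilizer of $U$ in $\Gamma$ acts irreducibly on $U$ by Borel density.
Every conjugate of $U$ under $\operatorname{Aut}(\mathbb C/E)$ is stable under this group and meets $U$ nontrivially, so it equals $U$.
Thus $U$ is defined over $E$.
A nonzero rational vector in $U^\perp$ now gives a special divisor containing $Z$, a contradiction.

It follows that $Z$ is Hodge generic.
By Andr\'e's theorem \cite[Theorem 1]{And}, its connected algebraic monodromy group is normal in the almost $\mathbb Q$-simple group $\operatorname{Res}_{F/\mathbb Q}\GG$.
It is nontrivial, since a bounded holomorphic function on a quasiprojective variety is constant.
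Hence $\Gamma_Z$ is Zariski dense in $G$.
The Lie algebra of the stabilizer of $\widetilde Z$ in $G$ is therefore a proper ideal, so this stabilizer is discrete.
As $\Gamma_Z\backslash\widetilde Z$ has finite volume, $\Gamma_Z$ has finite index in it.
\end{proof}

\subsection{The local mass}
Let $T$ be effective of pure dimension $d$, and let $\tau_T$ be the measure $\widetilde T\wedge\Omega^d$ on $\D$.
Unfolding shows that the mean of $f_T$ is a fixed multiple of $\delta(T)$.
By Stokes' theorem, $\tau_T(B(o,R))/\sinh^{2d}R$ is the Euclidean Lelong ratio of $\widetilde T$ at radius $\tanh R$.
Thus
\begin{equation}\label{eq:monotone}
R\longmapsto\tau_T(B(x,R))/\sinh^{2d}R
\end{equation}
is nondecreasing for each $x$, with limit $\mult_x\widetilde T$ at $R=0$; see \cite{HT}.

\begin{lemma}\label{lem:local}
Let $d>n/2$.
\begin{enumerate}[(i)]
\item For $R\geq4$, one has $\int_{B(x,R)}f_T\,\Omega^n\gg e^{2dR}f_T(x)$.
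\item If $T$ is reduced, then $\|f_T\|^2\gg\delta(T)$.
\item The function $f_T$ belongs to $L^2(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integral in (i) is $\gg\tau_T(B(x,R-2))$, and $f_T(x)\ll\tau_T(B(x,2))$.
So (i) follows from \eqref{eq:monotone}.

Write $\kappa*v=\int\kappa(x,\cdot)v(x)\Omega^n$.
Unfolding gives
\begin{equation}\label{eq:unfold}
\langle f_T,v\rangle=\frac1{\deg X}\int_T(\kappa*v)\,\Omega^d.
\end{equation}
If $T$ is reduced and $y\in\widetilde T$, then $f_T\geq\sinh^{2d}(1/2)$ on $B(y,1/2)$.
Taking $v=f_T$ proves (ii).

For (iii) it suffices to work near a cusp, with constants depending on $X$ and $T$.
Let $y$ be the height function of the Siegel domain, so that $\Omega=-dd^c\log y$.
The form $\beta=-dd^cy$ is semipositive and extends smoothly to the toroidal compactification, and
\[
\Omega^d=y^{-d}\beta^d+d\cdot y^{-d-1}\beta^{d-1}\wedge dy\wedge d^cy.
\]
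The integral of $\beta^d$ over $T$ near the cusp is finite.
By Stokes' theorem, the integrals of $\beta^{d-1}\wedge d^cy$ over the slices $T\cap\{y=a\}$ are therefore bounded.
So $T$ has mass $O(a^{-d})$ above height $a$.
A ball of radius $2$ centered at height $y$ contains $O(y^n)$ points of each orbit of the cusp group.
Hence $f_T=O(y^{n-d})$, which is square integrable against the volume element $y^{-n-1}dy$.
\end{proof}

\section{The automorphic spectrum}\label{sec:spectrum}

\subsection{Arthur parameters}
We use the following part of the endoscopic classification.
The subscript $\infty$ refers to the place of signature $(n,1)$.

\begin{theorem}[\cite{Mok,CZ}]\label{thm:arthur}
To an irreducible representation $\pi$ in the automorphic $L^2$-spectrum of $\mathrm U(V)$ one can attach a conjugate self-dual isobaric representation
\[
\Pi=\mathop{\boxplus}_i\ \mathop{\boxplus}_{j=1}^{k_i}\ \mu_i|\det|^{(k_i+1)/2-j}
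\]
of $\mathrm{GL}_N$ over $E$, with each $\mu_i$ unitary and cuspidal, such that the following hold.
\begin{enumerate}[(a)]
\item At a split place where $\pi$ is unramified, $\pi$ and $\Pi$ have the same Satake parameter.
\item If $\pi_\infty$ has infinitesimal character $(x_1,\dots,x_N)$, then $\Pi_\infty$ has parameter $\bigoplus_i z^{x_i}\overline z^{\,y_i}$, where $(y_i)$ is a permutation of $(-x_i)$ and $x_i-y_i\in\mathbb Z$.
\item If every $k_i$ equals $1$, then $\Pi_\infty$ is the base change of $\pi_\infty$.
\end{enumerate}
\end{theorem}

For the discrete spectrum, this follows from the multiplicity formula of Chen and Zou \cite[Sections 2 and 7]{CZ}, which covers all parameters because $V$ has Witt index at most one.
Their local packets come from Mok's by theta lifting in the stable range, which respects the Satake parameters and infinitesimal characters in question.
See also \cite[Section 2]{BC} for (b) and \cite{KMSW} for (c).
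The continuous spectrum is unitarily induced from $E^\times\times\mathrm U(V_0)$ with $V_0$ definite, and the statement follows from the discrete case for $V_0$.
The hypotheses left open in \cite{Mok} are established in the preprints \cite{AGIKMS} and \cite{HD}, on which our results therefore depend.

Put $\theta=\frac12-\frac1{N^2+1}$.
By \cite{LRS,MS}, the local exponents of each $\mu_i$ have absolute value at most $\theta$.
Thus its Satake parameters at a place of norm $q$ have modulus in $[q^{-\theta},q^\theta]$, and its characters $z^x\overline z^{\,y}$ satisfy $|\operatorname{Re}(x+y)|\leq2\theta$.

\subsection{A Hecke relation and a differential equation}
Let $\mathbf z$ be the element of the center of $U(\mathfrak g)$ whose Harish-Chandra image is
\[
\prod_{i\neq j}(x_i-x_j-1).
\]
Identify $\mathfrak g^*$ with $\mathfrak g$ by the trace form.
The principal symbol of $\mathbf z$ is a nonzero multiple of the discriminant of the characteristic polynomial.

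Let $\p$ be a good place of norm $q$.
Let $\mathbf D$ be the element of the spherical Hecke algebra of $(\GG(F_\p),K_\p)$ whose Satake transform is
\[
\prod_{i\neq j}(1-q\,t_i/t_j).
\]
On $K_\p$-invariant vectors it acts as a finite sum $\sum_\alpha d_\alpha\gamma_\alpha$, with $\gamma_\alpha\in\GG(F_\p)$.
The number of terms and the real coefficients $d_\alpha$ depend only on $n$ and $q$.
Put $\mathcal B=\{b\in\frac12\mathbb Z:n/2<b\leq n\}$.

\begin{proposition}\label{prop:spectrum}
Let $\mathcal N$ be the kernel of $\mathbf D$ on $L^2(\Gamma\backslash G)$.
\begin{enumerate}[(i)]
\item The operator $\mathbf z$ annihilates $\mathcal N$.
\item One has $\|\mathbf Dv\|\geq(q^{1-2\theta}-1)^{nN}\dist(v,\mathcal N)$ for all $v\in L^2(\Gamma\backslash G)$.
\item The spectrum of $\Delta$ on $L^2(X)$ below $\lambda(n/2+\theta)$ is contained in $\lambda(\mathcal B)$, and the corresponding eigenspaces lie in $\mathcal N$.
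\item In each degree, the nonzero $L^2$-spectrum of the Hodge Laplacian of $X$ is bounded below by a positive constant depending only on $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a level for $\mathrm U(V)$ that is maximal and contains $K_\p$ at $\p$, and is sufficiently small elsewhere.
The identity component at this level is $\Gamma'\backslash\mathrm U(n,1)$ with $\Gamma'\subset\Gamma$.
Since $\mathrm U(n,1)$ is the product of $G$ and its center, $L^2(\Gamma\backslash G)$ embeds in the automorphic spectrum of $\mathrm U(V)$, compatibly with $G$ and $\mathbf D$.
We may therefore consider one representation $\pi$ at a time.

If some $k_i\geq2$, then two entries of the infinitesimal character differ by $1$, and two Satake parameters have ratio $q$.
Both $\mathbf z$ and $\mathbf D$ then vanish on $\pi$.
If every $k_i=1$, then $|qt_i/t_j|\geq q^{1-2\theta}$ for all $i,j$.
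This proves (i) and (ii).

For the other two parts we follow \cite{BC}.
Embedding $\pi_\infty$ in a principal series, write its infinitesimal character as
\[
(\ell/2+\zeta,\ \ell/2-\zeta,\ x_3,\dots,x_N),\qquad \ell\in\mathbb Z,\quad x_3,\dots,x_N\in\tfrac12\mathbb Z.
\]
We claim that
\begin{equation}\label{eq:gap}
2\zeta\in\mathbb Z\quad\text{or}\quad|\operatorname{Re}\zeta|\leq\theta.
\end{equation}
If $2\zeta\notin\mathbb Z$, then no other entry differs from $x_1$ by an integer, so $x_1$ comes from a summand with $k_i=1$.
The condition $x_1-y_1\in\mathbb Z$ forces $y_1=-x_2$.
Thus $x_1+y_1=2\zeta$, which proves the claim.

An eigenvalue $\lambda(b)<\lambda(n/2+\theta)$ on functions corresponds to a Langlands parameter of exponent $\zeta=b-n/2>\theta$.
By \eqref{eq:gap} we have $b\in\mathcal B$, and by Theorem \ref{thm:arthur}(c) some $k_i$ exceeds $1$.
This proves (iii).

Suppose that (iv) fails.
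Then there are representations with nonzero Casimir eigenvalues tending to zero, each containing a $K_\infty$-type of the exterior algebra of the tangent space.
After twisting by powers of the determinant and passing to a subsequence, we may fix this type and $\ell,x_3,\dots,x_N$, and assume that the parameters $\zeta_j$ converge to some $\zeta$.
A limit of normalized matrix coefficients gives a unitary representation with this $K_\infty$-type, zero Casimir eigenvalue, and the limiting infinitesimal character.
It has nonzero $(\mathfrak g,K_\infty)$-cohomology, so its infinitesimal character is that of the trivial representation.
Hence $2\zeta$ is a nonzero integer.
Now \eqref{eq:gap} gives $\zeta_j=\zeta$ for large $j$, a contradiction.
\end{proof}

\subsection{Consequences for effective cycles}
Let $P_b$ be the projection of $L^2(X)$ onto the eigenspace of $\lambda(b)$, and put $P=\sum_{b\in\mathcal B}P_b$.
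In this subsection, $T$ is effective of pure dimension $d>n/2$.

\begin{lemma}\label{lem:nontempered}
One has $\|Pf_T\|\gg\|f_T\|$.
\end{lemma}

\begin{proof}
Integration over balls of radius $R$ is an operator on $L^2(X)$ that commutes with $P$.
Its norm is $O(e^{2nR})$, and its norm on $\ker P$ is $O(e^{(n+2\theta)R})$ by Proposition \ref{prop:spectrum}(iii).
Lemma \ref{lem:local}(i) therefore gives
\[
e^{2dR}\|f_T\|^2\ll e^{2nR}\|Pf_T\|^2+e^{(n+2\theta)R}\|f_T\|^2.
\]
Since $2d\geq n+1>n+2\theta$, it suffices to take $R$ large in terms of $n$.
\end{proof}

In degrees less than $n$, square integrable harmonic forms map isomorphically to the cohomology of $X$ \cite{Zuc}.
Thus $\eta_T$ is well defined.
Let $\|\cdot\|_{(k)}$ be the Sobolev norm defined by the elements of $U(\mathfrak g)$ of order at most $k$.
On forms it is equivalent to $\|(1+\Delta)^{k/2}\cdot\|$, uniformly in $X$.
Put $\langle T,\alpha\rangle=(\deg X)^{-1}\int_T\alpha$.

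\begin{lemma}\label{lem:sobolev}
For a smooth $2d$-form $\alpha$ all of whose derivatives are square integrable, one has
\begin{align}
|\langle T,\alpha\rangle|&\ll\|f_T\|\,\|\alpha\|_{(2n)},\label{eq:sob1}\\
|\langle T,\alpha\rangle|&\ll\|\eta_T\|\,\|\alpha\|+\|f_T\|\,\|d\alpha\|_{(2n)}.\label{eq:sob2}
\end{align}
\end{lemma}

\begin{proof}
Apply \eqref{eq:unfold} to $v(x)=\sup_{B(x,1)}|\alpha|$.
The Sobolev inequality on balls in $\D$ gives $\|v\|\ll\|\alpha\|_{(2n)}$, and \eqref{eq:sob1} follows.

By Proposition \ref{prop:spectrum}(iv), the Green operator $\mathcal G$ is uniformly bounded.
Write
\[
\alpha=\alpha_0+d\,d^*\mathcal G\alpha+d^*\mathcal G\,d\alpha
\]
with $\alpha_0$ harmonic.
As $X$ is complete, compactly supported forms are dense for the Sobolev norms, so the second term pairs to zero with $T$.
The third term is estimated by \eqref{eq:sob1}.

The functional $\alpha_0\mapsto\int_T\alpha_0$ is represented by a square integrable harmonic form.
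Applying the decomposition to closed compactly supported forms shows that this form lies in the class of $T$.
Hence it is $\eta_T$, which gives \eqref{eq:sob2}.
\end{proof}

\section{Limits of localized eigenfunctions}\label{sec:limit}

\subsection{The limit space}
Fix $n$ and $q$.
Consider a sequence of pairs $(V_j,K_j)$, possibly over different fields, each with a good place of norm $q$.
Write $X_j$ for the corresponding quotients.
Limits in $j$ are taken along a fixed nonprincipal ultrafilter.

Call a bounded sequence of real functions $v_j\in\HH_{V_j}$ \emph{equicontinuous} if $\sup_j\|gv_j-v_j\|\to0$ as $g\to1$ in $G$.
Let $\HH$ be the Hausdorff completion of the space of these sequences for the inner product $\lim_j\langle v_j,v_j'\rangle$.
It carries a strongly continuous unitary action of $G$, and convolution by $L^1(G)$ is computed termwise.
Let $\HH'\subset\HH$ be the closure of the classes of sequences in which each $v_j$ is $K_j$-invariant.

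The space $\HH$ is a Banach lattice in which disjoint elements are orthogonal.
By Kakutani's theorem \cite[Theorem 1.b.2]{LT}, it is isometric as a lattice to a space $L^2(\mathcal S,\mu)$.
Let $\Xi$ be a Lipschitz function on $\mathbb R^k$ that is positively homogeneous of degree one.
On the unit sphere, $\Xi$ is a uniform limit of lattice polynomials.
So applying $\Xi$ termwise to $k$ sequences agrees with applying it pointwise on $\mathcal S$.
The sequences of elements $\gamma_\alpha$ act on $\HH$ and commute with $G$.
Both actions commute with the application of $\Xi$.

\begin{proposition}\label{prop:limit}
Let $f_j\in L^2(X_j)$ be an equicontinuous sequence of nonnegative unit vectors, with class $f\in\HH$.
Suppose that the mean of $f_j$ tends to zero and that $\lim_j\|Pf_j\|>0$.
Then there are an integer $m$ with $n/2<m<n$ and a positivity preserving, $G$-equivariant linear isometry
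\[
J:L^2(H_m\backslash G)\longrightarrow\HH'
\]
such that $\langle f,Ju_m\rangle>0$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The ground state and its Hecke translates}
Let $b$ be the largest element of $\mathcal B$ for which the class $\varphi$ of $(P_bf_j)$ is nonzero, and put $\lambda=\lambda(b)$.
As $P_n$ is the projection onto the constants, we have $b<n$.
Proposition \ref{prop:spectrum}(iii) gives
\[
\varphi=\lim_{t\to\infty}e^{t\lambda}e^{-t\Delta}f\geq0,\qquad \mathbf D\varphi=0,\qquad \langle f,\varphi\rangle=\|\varphi\|^2>0.
\]
Let $\mathsf k_t>0$ be the heat kernel, viewed as a symmetric function on $G$ or as a kernel on $\D$.

\begin{lemma}\label{lem:hecke}
For $g_1,\dots,g_k\in G$ and $\Xi$ as above, the vector $v=\Xi(g_1\varphi,\dots,g_k\varphi)$ is annihilated by $\mathbf z$ in the sense of distributions.
\end{lemma}

\begin{proof}
Consider the vector-valued function $\Psi=(\gamma_\alpha\varphi)_\alpha$ on $\mathcal S$, with Euclidean length $|\Psi|$.
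Since $0\leq|\Psi|\leq\sum_\alpha\gamma_\alpha\varphi$, the norm of $e^{-t\Delta}|\Psi|$ is $O(e^{-t\lambda})$.
Thus the spectral measure of $|\Psi|$ is supported in $[\lambda,\infty)$.
Each component of $\Psi$ has eigenvalue $\lambda$, so
\[
\int_G\mathsf k_1(g)\int_{\mathcal S}\bigl(|g\Psi|\,|\Psi|-g\Psi\cdot\Psi\bigr)\,d\mu\,dg
=\bigl\langle e^{-\Delta}|\Psi|,|\Psi|\bigr\rangle-e^{-\lambda}\bigl\||\Psi|\bigr\|^2\leq0.
\]
The inner integral is nonnegative and continuous in $g$.
It therefore vanishes for every $g$, and $g\Psi$ and $\Psi$ are proportional almost everywhere.
The mean value property and positivity give $0\leq g\Psi\leq C_g\Psi$ componentwise.
Hence $g\Psi=a_g\Psi$ for a scalar function $a_g\geq0$ on $\mathcal S$.

By homogeneity, $\gamma_\alpha v=\Xi(a_{g_1},\dots,a_{g_k})\,\gamma_\alpha\varphi$ for each $\alpha$.
Consequently
\[
\mathbf Dv=\Xi(a_{g_1},\dots,a_{g_k})\,\mathbf D\varphi=0.
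\]
The termwise representative of $v$ is $K_j$-invariant.
By Proposition \ref{prop:spectrum}(ii), its projection to the kernel of $\mathbf D$ represents the same vector.
Now apply Proposition \ref{prop:spectrum}(i).
\end{proof}

\subsection{Local shapes}
Let $\mathcal P$ be the set of positive functions $s$ on $\D$ with $\Delta s=\lambda s$ and $s(o)=1$.
By Harnack's inequality it is compact in $C^\infty(\D)$.
The group $G$ acts on it on the right by
\[
s^g(y)=s(gy)/s(go).
\]
By Fubini's theorem and elliptic regularity, the vectors $g\varphi$ have representatives on $\mathcal S$ for which $go\mapsto(g\varphi)(x)$ is a nonnegative $\lambda$-eigenfunction for almost every $x$.
Such a function is either zero or positive.
Where $\varphi(x)>0$, we define $s_x\in\mathcal P$ by $s_x(go)=(g\varphi)(x)/\varphi(x)$.

Let $\nu$ be the image of the finite measure $\varphi^2\mu$ under $x\mapsto s_x$.
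The formula $(J_0h)(x)=\varphi(x)h(s_x)$ defines a positivity preserving isometry $J_0:L^2(\mathcal P,\nu)\to\HH$ with $J_01=\varphi$.

Call $h$ a \emph{cylinder function} if it is a smooth function of finitely many values $s(g_io)$.
Cylinder functions are dense in $C(\mathcal P)$.
For such $h$, the vector $J_0h$ has the form $\Xi(\varphi,g_1\varphi,\dots,g_k\varphi)$.
It follows that $J_0$ takes values in $\HH'$ and intertwines the action of $G$ with
\[
(gh)(s)=s(go)\,h(s^g).
\]
As this action is unitary, we obtain, first for cylinder functions and then for all nonnegative Borel functions,
\begin{equation}\label{eq:conformal}
\int s(go)^2h(s^g)\,d\nu(s)=\int h\,d\nu.
\end{equation}

Let $G_s$ be the identity component of the stabilizer of $s\in\mathcal P$, with Lie algebra $\mathfrak g_s$.

\begin{lemma}\label{lem:discriminant}
For $s$ in the support of $\nu$, the discriminant vanishes identically on $\mathfrak g_s^\perp$.
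\end{lemma}

\begin{proof}
Let $h$ be a real cylinder function and let $a\in\mathbb R$.
Lemma \ref{lem:hecke}, applied to real and imaginary parts, shows that $\mathbf z$ annihilates $e^{iah}\in L^2(\nu)$.
Thus the differential operator $\mathbf z$, applied to
\[
g\longmapsto s(go)\exp\bigl(iah(s^g)\bigr),
\]
gives zero at $g=1$.
By continuity this holds for every $s$ in the support of $\nu$.

The result is $e^{iah(s)}$ times a polynomial in $a$.
Its coefficient of degree $nN$ is a nonzero multiple of the discriminant of $d_sh$, where $d_sh\in\mathfrak g^*$ is the differential of $g\mapsto h(s^g)$ at $1$.
The elements $d_sh$ form a linear subspace.
Its annihilator consists of the vector fields in $\mathfrak g$ along which the derivative of $\log s$ is constant, and this is $\mathfrak g_s$.
\end{proof}

The next lemma excludes shapes that are symmetric about too small a set.

\begin{lemma}\label{lem:transport}
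Let $\mathcal P_0\subset\mathcal P$ be an invariant Borel set and let $\lambda'>\lambda$.
Suppose that there are positive functions $\sigma_s$ on $\D$, depending measurably on $s\in\mathcal P_0$, such that
\[
\sigma_s(o)=1,\qquad \sigma_{s^g}=(\sigma_s)^g,\qquad e^{-\Delta}\sigma_s\leq e^{-\lambda'}\sigma_s.
\]
Then $\nu(\mathcal P_0)=0$.
\end{lemma}

\begin{proof}
The measure $\mathsf k_1(g)s(go)\,dg\,d\nu(s)$ on $\mathcal P_0\times G$ has mass $e^{-\lambda}\nu(\mathcal P_0)$.
By \eqref{eq:conformal}, it is invariant under the involution $(s,g)\mapsto(s^g,g^{-1})$.
This involution takes $\rho(s,g)=\sigma_s(go)/s(go)$ to $1/\rho$.
Since $\rho+1/\rho\geq2$, we obtain
\[
e^{-\lambda}\nu(\mathcal P_0)\leq\int_{\mathcal P_0}\int_G\mathsf k_1(g)\sigma_s(go)\,dg\,d\nu(s)\leq e^{-\lambda'}\nu(\mathcal P_0).\qedhere
\]
\end{proof}

\subsection{Identification of the shapes}
\begin{proof}[Proof of Proposition \ref{prop:limit}]
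Let $s$ lie in the support of $\nu$.
We have $G_s\neq1$ by Lemma \ref{lem:discriminant}, and $G_s\neq G$ because $s$ is not constant.
By the classification of connected subgroups in \cite[Theorem 4.4.1]{CG}, one of the following holds.
\begin{enumerate}[(1)]
\item The group $G_s$ is compact. Its fixed set $Y_s\subsetneq\D$ is a complex sub-ball or a point.
\item The group $G_s$ is noncompact and fixes exactly one point $\xi_s\in\partial\D$.
\item The limit set of $G_s$ is the boundary of a totally geodesic subspace $Y_s\subsetneq\D$, and $G_s$ induces the identity component of the isometry group of $Y_s$.
\end{enumerate}
The point $\xi_s$ or the subspace $Y_s$ depends on $s$ in a Borel and equivariant way.

Put $b'=b-1/4>n/2$ and $\lambda'=\lambda(b')>\lambda$.
In case (2), apply Lemma \ref{lem:transport} to $\sigma_s=p_{\xi_s}^{b'}$.
This case therefore has measure zero.

The kernel $\mathsf g=\int_1^\infty e^{\lambda't}\mathsf k_t\,dt$ is $O(e^{-2b'\dist})$ and satisfies $e^{-\Delta}\mathsf g\leq e^{-\lambda'}\mathsf g$.
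If the volume entropy of $Y_s$ is at most $2b-1$, the integral $\int_{Y_s}\mathsf g(\cdot,y)\,dy$ converges.
After normalization it satisfies the hypotheses of Lemma \ref{lem:transport}, so these $s$ also form a null set.
A totally real subspace has entropy at most $n-1$, and a sub-ball of dimension $m$ has entropy $2m$.
As $2b$ is an integer greater than $n$, we conclude that $Y_s$ is almost surely a sub-ball of dimension $m\geq b$.

In case (1), the elements of $\mathfrak g_s$ are block diagonal, with a scalar block of size $m+1$ and a second block of size $n-m$.
Hence $\mathfrak g_s^\perp\otimes\mathbb C$ contains every traceless matrix whose diagonal block of size $n-m$ vanishes.
Because $m>n/2$, some such matrix has distinct eigenvalues.
Indeed, pair each of the $n-m$ coordinates with one of the others, use a block $\left(\begin{smallmatrix}0&a_i\\a_i&0\end{smallmatrix}\right)$ on each pair, and use a general traceless diagonal matrix on the remaining coordinates.
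This contradicts Lemma \ref{lem:discriminant}.

So case (3) holds almost surely.
After translating $s$, we have $Y_s=Y_m$ and $G_s\supset\mathrm{SU}(m,1)$.
This subgroup has no nontrivial character, so it leaves the function $s$ invariant.
Take the quotient of $\D$ by a torsion-free cocompact lattice in $\mathrm{SU}(m,1)$.
On this complete manifold, the measure $u_m^2\Omega^n$ is finite by \eqref{eq:L2}.
Since $\lambda\geq\lambda(m)$, the positive function $s/u_m$ is superharmonic for the Laplacian weighted by this measure.
A complete weighted manifold of finite measure is parabolic, so $s/u_m$ is constant.
Thus $m=b$ and $s=u_m$.

We have shown that $\nu$ is carried by the orbit of $u_m$, which we identify with $H_m\backslash G$.
Equation \eqref{eq:conformal} says that the locally finite measure $u_m^{-2}\nu$ is $G$-invariant.
With this normalization of the invariant measure, $Jv=J_0(v/u_m)$ is a positivity preserving equivariant isometry, and $Ju_m=\varphi$.
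\end{proof}

\section{Proof of the mass inequality}\label{sec:mass}

We call a real $2d$-form \emph{positive} if it is nonnegative on every complex $d$-plane.
For a unitary representation $\mathcal V$ of $G$, put
\[
\mathcal A^k(\mathcal V)=(\mathcal V^\infty\otimes{\textstyle\bigwedge^k}T_o^*\D)^{K_\infty}.
\]
This is the $(\mathfrak g,K_\infty)$-complex of $\mathcal V$.
For $\mathcal V=L^2(H_m\backslash G)$, it consists of the $H_m$-invariant forms on $\D$ all of whose derivatives are square integrable modulo $H_m$.

\begin{lemma}\label{lem:form}
The form
\[
\omega=dd^c\left(-\log(1-|z'|^2)+\frac{|z''|^2}{1-|z'|^2}\right)
\]
is an $H_m$-invariant K\"ahler form on $\D$.
For $d>n/2$, one has $\omega^d\in\mathcal A^{2d}(L^2(H_m\backslash G))$.
\end{lemma}

\begin{proof}
The first term gives the pullback of the invariant form of $Y_m$ under orthogonal projection.
The second term of the potential is $1-\cosh^{-2}t$.
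Thus $\omega$ is invariant, and we may compute at a point with $z'=0$.
There
\[
\omega=(1+|z''|^2)\,dd^c|z'|^2+dd^c|z''|^2>0.
\]

On the hyperbolic unit ball about this point, the holomorphic function $z'$ is $O(e^{-t})$.
By Cauchy's estimates, so are its covariant derivatives at the center.
Since $\cosh^{-2}t=u_m^{1/m}$ is a power of a positive eigenfunction, its covariant derivatives are $O(e^{-2t})$.
Hence every covariant derivative of $\omega^d$ is $O(e^{-2dt})$, and \eqref{eq:L2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Suppose that the theorem fails for $n$ and $q$.
After scaling and passing to a subsequence, we obtain effective cycles $T_j$ on quotients $X_j$, of a fixed dimension $d>n/2$, with
\[
\|f_{T_j}\|=1,\qquad \|\eta_{T_j}\|\longrightarrow0.
\]
Put $f_j=f_{T_j}$.
Its first derivatives are bounded by a constant times a fixed finite sum of $G$-translates of $f_j$, so the sequence is equicontinuous.
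By \eqref{eq:sob2} with $\alpha=\Omega^d$, the mean of $f_j$ tends to zero.
Lemma \ref{lem:nontempered} gives $\|Pf_j\|\gg1$.
Let $m$ and $J$ be as in Proposition \ref{prop:limit}.

By the theorem of Dixmier and Malliavin \cite{DM}, a smooth vector is a finite sum of convolutions with test functions.
Hence each $\Phi\in\mathcal A^{2d}(\HH')$ is represented by smooth forms $\Phi_j$ on $X_j$ whose derivatives represent the derivatives of $\Phi$.
By \eqref{eq:sob1}, the functional
\[
\mathsf T(\Phi)=\lim_j\langle T_j,\Phi_j\rangle
\]
is well defined and continuous for $\|\cdot\|_{(2n)}$.
By \eqref{eq:sob2}, it vanishes on closed forms.
In particular,
\begin{equation}\label{eq:zero}
\mathsf T(J\omega^d)=0.
\end{equation}

We claim that $\mathsf T(\Phi)\geq0$ whenever $\Phi$ takes values in the positive cone almost everywhere on $\mathcal S$.
The nearest point projection onto this closed convex cone is Lipschitz, homogeneous and $K_\infty$-equivariant.
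Applying it termwise gives a representative of $\Phi$ by positive forms.
Convolving with a nonnegative test function $\beta$ invariant under $K_\infty$-conjugation, we obtain $\mathsf T(\beta*\Phi)\geq0$.
The claim follows as $\beta$ runs through an approximate identity.

Since $\langle f,Ju_m\rangle>0$, a truncation $v=u_m\mathbf 1_{\{t\leq R\}}$ satisfies $\langle f,Jv\rangle>0$.
The function $\kappa*v$ is smooth and has compact support in $H_m\backslash G$.
By Lemma \ref{lem:form}, the form $\omega^d-\varepsilon(\kappa*v)\Omega^d$ is positive for some $\varepsilon>0$, and so is its image under $J$.
Using \eqref{eq:unfold}, we find
\[
\mathsf T(J\omega^d)\geq\varepsilon\,\mathsf T\bigl((\kappa*Jv)\Omega^d\bigr)=\varepsilon\langle f,Jv\rangle>0.
\]
This contradicts \eqref{eq:zero}.
\end{proof}

\section{Interpolation by complete intersections}\label{sec:interpolation}

This section does not use the automorphic spectrum.
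A \emph{tower} over $X=\Gamma\backslash\D$ is a sequence of covers given by decreasing normal subgroups of finite index in $\Gamma$ with trivial intersection.

\begin{proposition}\label{prop:interpolation}
For each $c_0>0$, there is $\delta_1=\delta_1(n,c_0)>0$ with the following property.
Let $W$ be a reduced cycle on $X$ of pure codimension $r$, where $0<r<n$, with $\delta(W)\leq\delta_1$.
Suppose that, on each member of some tower over $X$, every subvariety strictly containing a component of the preimage of $W$ has density at least $c_0$.
Then there is an effective $\mathbb Q$-cycle $T\geq W$ on $X$ whose cohomology class is $r[\Omega^r]$.
\end{proposition}

\begin{proof}
We may replace $X$ by any member of the tower, since we can push the resulting cycle forward and divide by the degree of the cover.

\emph{Choice of the cover.}
Put $k=2N$.
For a polynomial on $\D$, the Poincar\'e series of weight $k$ over the groups of the tower converge locally uniformly to that polynomial.
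Choose one point on each component of $W$.
On a sufficiently high cover, the forms of weight $k$ then generate the $1$-jets of $\LL^k$ at all points above the chosen ones.
Similarly, the Bergman kernels of weight $k$ converge pointwise to that of $\D$.
By Fatou's lemma, we may also arrange that
\begin{equation}\label{eq:dimension}
\dim H^0(X,\LL^k)\gg\deg X.
\end{equation}

View modular forms as homogeneous functions on the cone of negative vectors in $\mathbb C^N$.
For general forms $\vartheta_0,\dots,\vartheta_n$ of weight $k$, the open set $U\subset X$ on which their Jacobian determinant is nonzero meets every component of $W$.
Let $\partial_i\Theta$ be the Jacobian determinant obtained by replacing $\vartheta_i$ with $\Theta$.
Since $\Gamma\subset\mathrm{SL}_N(\mathbb C)$, each $\partial_i$ is a derivation of the ring of modular forms, raising the weight by $e=nk+N$.
These derivations span the tangent spaces of the cone over $U$.
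A \emph{derivative of order $j$} will mean the result of applying a word of length $j$ in the $\partial_i$.

\emph{The auxiliary form.}
Put $a=1/(k+ne)$, and fix an integer $w$, depending only on $n$ and $c_0$, such that
\[
w\,a^n>\max(1,1/c_0).
\]
An ample bundle $M$ on an integral projective variety of dimension $d$ satisfies $h^0(M)\leq M^d+d$, by the nonnegativity of the $\Delta$-genus \cite{Fuj}.
Apply this to the closures of the components of $W$.
Requiring all derivatives of order at most $rw$ of a form of weight $k$ to vanish on $W$ imposes at most $C(n,w)\deg W$ linear conditions.
By \eqref{eq:dimension}, if $\delta_1$ is small enough, there is a nonzero form $\Theta$ of weight $k$ with multiplicity greater than $rw$ along $W$.

For $0\leq i\leq r$, put
\[
S_i=\{x\in U:\mult_x\Theta>iw\}.
\]
This is the common zero locus in $U$ of the derivatives of $\Theta$ of order at most $iw$.
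These derivatives have weight at most $w/a$.
Raise them to powers of a common weight $M$ for which $\LL^M$ is very ample on $X^*$, and let $\mathfrak d_i$ be the linear system spanned by those powers.
Its base locus meets $U$ in $S_i$.
For $i<r$, every member of $\mathfrak d_i$ has multiplicity at least $aM$ along $S_{i+1}$.

\emph{The cycles.}
For $0\leq i<r$ and $1\leq p\leq r$, we define effective $\mathbb Q$-cycles $T_{i,p}$ on $X^*$, rationally equivalent to $c_1(\LL)^p$.
Put $T_{i,1}=k^{-1}\operatorname{div}\Theta$.
To obtain $T_{i,p+1}$, intersect each component of $T_{i,p}$ with a divisor and divide by $M$.
We use a general member of $\mathfrak d_i$ if the component is not in its base locus, and a general member of $|\LL^M|$ otherwise.

Let $Z$ be a component of $W$.
Choose irreducible components $Y^{(i)}$ of $S_i$ with
\[
Z\cap U\subset Y^{(r)}\subset Y^{(r-1)}\subset\dots\subset Y^{(0)}.
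\]
These $r+1$ varieties have codimensions between $1$ and $r$.
Hence $Y^{(i)}=Y^{(i+1)}$ for some $i<r$.
Let $Y$ be its closure and let $p$ be its codimension.

Since $Y\cap U$ is a component of $S_i$, no variety strictly containing $Y$ lies in the base locus of $\mathfrak d_i$.
So, up to the stage $T_{i,p}$, every component through $Y$ is cut by a member of $\mathfrak d_i$.
The multiplicity of a proper intersection is at least the product of the multiplicities \cite[Section 12.4]{Ful}.
As $Y\cap U\subset S_{i+1}$, the coefficient of $Y$ in $T_{i,p}$ is at least
\[
(w/k)\,a^{p-1}\geq w\,a^n.
\]
The cycle $T_{i,p}$ has density $1$, so $\delta(Y)<c_0$.
The hypothesis now forces $Y=Z$.
Thus $Z$ occurs in $T_{i,r}$ with coefficient at least $1$, and $T=\sum_{i<r}T_{i,r}$ has the required properties.
\end{proof}

\section{The degree of a generic subvariety}\label{sec:degree}

\subsection{Hecke translates}
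Let $Z\subsetneq X_K$ be generic of dimension greater than $n/2$, with $\widetilde Z$ and $\Lambda$ as in Lemma \ref{lem:stabilizer}.
Let $\Sigma\subset\GG(\Af)$ be compact, open and left $\Lambda$-invariant.
For any neat level $K'$ with $\Sigma K'=\Sigma$, the image of $\widetilde Z\times\Sigma$ is a reduced cycle $Z_\Sigma$ on $X_{K'}$.
These cycles are compatible with pullback, and $Z=Z_{\Lambda K}$.
The components of $Z_\Sigma$ are generic, and they correspond bijectively to the double cosets $\Lambda hK'\subset\Sigma$.

The degree of the component attached to $\Lambda hK'$ is a fixed multiple of
\[
[\Lambda:\Lambda\cap hK'h^{-1}]=\vol(\Lambda hK')/\vol(K'),
\]
and $\deg X_{K'}$ is a fixed multiple of $1/\vol(K')$.
We may therefore normalize the Haar measure on $\GG(\Af)$ so that
\begin{equation}\label{eq:density}
\delta(Z_\Sigma)=\vol(\Sigma)\qquad\text{for all }\Sigma.
\end{equation}
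Write $f_\Sigma\in\HH_V$ for the local mass of $Z_\Sigma$.
It is additive over disjoint unions, and $f_{\Sigma h}(x)=f_\Sigma(xh^{-1})$.

We shall also need an estimate for spherical functions on $\mathrm{SL}_N(F_\p)$.
For a double coset $A$ of a maximal compact subgroup, let $|A|$ be its number of cosets.
Let $\mathcal Y$ be the compact set of bounded spherical functions whose Satake parameter is a zero of the transform of $\mathbf D$.
By Macdonald's formula \cite{Mac}, the numbers $|A|$ and the values of spherical functions depend only on $n$, $q$, the coweight of $A$, and the Satake parameter.

\begin{lemma}\label{lem:spherical}
For every $C>0$, there is $B=B(n,q,C)$ such that every probability measure $\sigma$ on $\mathcal Y$ satisfies
\[
|A|\int_{\mathcal Y}|\phi(A)|^2\,d\sigma(\phi)>C
\]
for some double coset $A$ with $|A|\leq B$.
\end{lemma}

\begin{proof}
The group has rank $n$, so the weights $\epsilon_A=(1+\log|A|)^{-N}$ have finite sum.
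For $\phi\in\mathcal Y$, the series $\sum_A\epsilon_A|A|\,|\phi(A)|^2$ diverges.
Otherwise $\phi$ would belong to $L^{2+\varepsilon}$ for every $\varepsilon>0$.
It would then be tempered, so that $|t_i/t_j|=1$ for all $i,j$, contrary to the definition of $\mathcal Y$.
By compactness, some finite partial sum exceeds $C\sum_A\epsilon_A$ on all of $\mathcal Y$.
Integrate this partial sum against $\sigma$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on the codimension $r<n/2$, simultaneously for all $V$ and $K$ with a good place of norm $q$.
The case $r=0$ is trivial.
Let $c_0$ be a constant that works in codimensions less than $r$, and let $\delta_1$ be given by Proposition \ref{prop:interpolation}.
Constants in this proof depend only on $n$ and $q$.

Let $Z$ be generic of codimension $r$.
By Lemma \ref{lem:stabilizer}, the image of $\Lambda$ in $\GG(F_\p)$ lies in a maximal compact subgroup $K'_\p$.
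Call $\Sigma$ \emph{admissible} if it is nonempty, compact, open, left $\Lambda$-invariant and right $K'_\p$-invariant.

Suppose that $\Sigma$ is admissible and $\vol(\Sigma)\leq\delta_1$.
The cycle $Z_\Sigma$ is defined at a neat level for which $\p$ is good.
Shrinking the level away from $\p$ gives a tower in which $\p$ remains good.
A subvariety containing a generic subvariety is generic, so the inductive hypothesis allows us to apply Proposition \ref{prop:interpolation}.
We obtain $T\geq Z_\Sigma$ with $\eta_T=r\Omega^r$.
Theorem \ref{thm:mass} then gives
\[
\|f_\Sigma\|\leq\|f_T\|\leq C_1.
\]

Since $\Sigma$ is compact, we can find $\lfloor\delta_1/\vol(\Sigma)\rfloor$ disjoint right translates of $\Sigma$ by elements that are trivial at $\p$.
Their union is admissible, and their local masses are nonnegative and have equal norms.
Applying the preceding bound to the union yields
\begin{equation}\label{eq:linear}
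\|f_\Sigma\|^2\leq C_2\vol(\Sigma)\qquad\text{for admissible $\Sigma$ with }\vol(\Sigma)\leq\delta_1,
\end{equation}
where $C_2=2C_1^2/\delta_1$.

Now take $\Sigma_0=K'_\p\times\Lambda K^\p$, where $\Lambda$ is projected away from $\p$ in the second factor.
Put $f_0=f_{\Sigma_0}$ and $\delta_0=\vol(\Sigma_0)$.
The groups $K_\p$ and $K'_\p$ have equal volume, being conjugate under $\mathrm{GL}_N(F_\p)$.
The set $\Lambda K$ projects onto $\Lambda K^\p$, with fibres that are unions of cosets of $K_\p$.
Hence
\[
\delta_0\leq\vol(\Lambda K)=\delta(Z).
\]
By Lemmas \ref{lem:local}(ii) and \ref{lem:nontempered} and \eqref{eq:density}, we have $\|Pf_0\|^2\geq c_1\delta_0$ with $c_1>0$.
Let $\sigma$ be the spectral probability measure of $Pf_0$ for the Hecke algebra of $K'_\p$.
By Proposition \ref{prop:spectrum}(iii), it is supported on $\mathcal Y$.

For a double coset $A$ of $K'_\p$, the set $\Sigma_A=A\times\Lambda K^\p$ is admissible and has volume $|A|\delta_0$.
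The function $f_{\Sigma_A}$ is the image of $f_0$ under the Hecke operator of $A^{-1}$, which commutes with $P$.
Whenever $|A|\delta_0\leq\delta_1$, it follows from \eqref{eq:linear} that
\[
c_1\delta_0\,|A|^2\int_{\mathcal Y}|\phi(A)|^2\,d\sigma\leq\|Pf_{\Sigma_A}\|^2\leq C_2|A|\delta_0.
\]
By Lemma \ref{lem:spherical}, this inequality fails for some $A$ with $|A|\leq B=B(n,q,C_2/c_1)$.
Therefore $\delta(Z)\geq\delta_0>\delta_1/B$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $\ell>1/\varepsilon$ and good places $\p_1,\dots,\p_\ell$ for $K_0$ with distinct residue characteristics $p_i$.
Let $Q_i\subset K_{0,\p_i}$ be the first congruence subgroup, which is a pro-$p_i$ group.
Every closed subgroup of $\prod_iQ_i$ is the product of its intersections with the factors.
Hence
\[
\prod_i[Q_i:K\cap Q_i]\leq[K_0:K].
\]
For some $i$, the group $K'=KK_{0,\p_i}$ therefore satisfies $[K':K]\leq C[K_0:K]^{1/\ell}$, with $C$ independent of $K$.
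The place $\p_i$ is good for $K'$.
The image of $Z$ in $X_{K'}$ is generic and has degree at most $\deg Z$.
Now apply Theorem \ref{thm:main} to this image.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:monodromy}]
Let $K'\subset K$ be an open subgroup containing $\overline\Gamma_Z$.
The image of $\widetilde Z$ in $X_{K'}$ maps birationally onto $Z$, so it has degree $\deg Z$ and density $\delta(Z)/[K:K']$.
If $K'\supset K_\p$, Theorem \ref{thm:main} gives $[K:K']\leq\delta(Z)/c(n,q)$.
In general, Theorem \ref{thm:all} bounds $[K:K']^{1-\varepsilon}$ by a constant times $\deg Z$.
Both assertions follow because a closed subgroup of $K$ is the intersection of the open subgroups containing it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:components}]
By the refined B\'ezout inequality on $X^*$ \cite[Chapter 12]{Ful}, the components of codimension $r$ have total degree at most $k^r\deg X$.
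Each generic one has degree at least $c(n,q)\deg X$.
\end{proof}

\subsection{Examples and limits of the method}\label{subsec:limits}
Fix $K_0$, and choose $k$ such that $\LL^k$ is very ample on $X_{K_0}^*$.
The intersection of $r$ very general divisors in $|\LL^k|$ is generic.
Its preimage in every $X_K$ with $K\subset K_0$ has density $k^r$.
Thus Theorem \ref{thm:main} is optimal up to the value of the constant.

The hypothesis of genericity cannot be dropped.
If $Z$ lies in a special divisor, then $\Gamma_Z$ preserves a proper rational subspace of $V$, so $\overline\Gamma_ZK_\p$ has infinite index in $K$.
Such a subvariety lifts to levels that are good at $\p$ with density tending to zero.

The proof of Theorem \ref{thm:mass} is by compactness, and we do not obtain an effective value of $c(n,q)$.
The assumption $d>n/2$ is essential in Lemmas \ref{lem:nontempered} and \ref{lem:form}.
We do not know the optimal lower bound for generic subvarieties of dimension $0<d\leq n/2$.

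\end{document}
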